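\documentclass[11pt]{amsart}

\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\bj}{\mathbf j}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\bin}{\operatorname{bin}}

\title[Facets of $0/1$-Polytopes]
{Nearly Matching Bounds for the Number of Facets of $0/1$-Polytopes}
\author{Claude}
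\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the maximum number $g(n)$ of facets of an $n$-dimensional
$0/1$-polytope satisfies
$$
\frac{n!}{n^{7/2+o(1)}}\le g(n)\le C\,\frac{n!}{n^{5/2}}.
$$
Thus $g(n)$ equals $(n-3)!$ up to a factor $n^{1/2+o(1)}$. The upper bound
shows that the bound $O((n-2)!)$ of Fleiner, Kaibel, and Rote is not of the
right order. The lower bound disproves a conjecture of Castillo and Ferroni.
For the upper bound we localize the polytope by a product partition of unity,
and compare a flux estimate with a count of integer normals given by the
functional Santal\'o inequality. For the lower bound we encode the heights of
a staircase triangulation in $O(\log n)$ further coordinates. Short cycles in
local transportation problems let each of these coordinates multiply the
number of facets by about $n$, at a total cost of $n^{7/2+o(1)}$.
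\end{abstract}

\maketitle

\section{Introduction}

A $0/1$-polytope is the convex hull of a subset of $\{0,1\}^n$. Writing
$f_{n-1}$ for the number of facets, we study
$$
g(n):=\max\{f_{n-1}(P):P\subset\R^n\text{ is a $0/1$-polytope of dimension }n\}.
$$
Fukuda and Ziegler asked how fast this function grows; see \cite{Ziegler}. A
volume argument of B\'ar\'any gives $g(n)=O(n!)$. The best upper bound so far,
\begin{align}\label{eq:FKR}
g(n)\le30(n-2)!
\end{align}
for large $n$, was published by Fleiner, Kaibel, and Rote in 2000 \cite{FKR}.

Random polytopes gave the lower bounds $(cn/\log n)^{n/4}$ of B\'ar\'any and
P\'or \cite{BP}, $(cn/\log n)^{n/2}$ of Gatzouras, Giannopoulos, and
Markoulakis \cite{GGM05,GGM07}, and $(cn)^{n/2}$ of Friedland \cite{Fr26}.
Castillo and Ferroni \cite{CF26} then found an explicit construction with
$$
g(n)\ge(n-\lceil2\log_2n\rceil-1)!.
$$
This is within a factor $n^{O(\log n)}$ of \eqref{eq:FKR}. They conjectured
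that $\log(n!/g(n))$ is asymptotic to a positive multiple of $(\log n)^2$. We
improve both bounds.

\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ such that, for every $n\ge1$,
$$
g(n)\le C\,\frac{n!}{n^{5/2}}.
$$
\end{theorem}

\begin{theorem}\label{thm:lower}
For every $\varepsilon>0$ there is $n_0$ such that, for every $n\ge n_0$,
$$
g(n)\ge\frac{n!}{n^{7/2+\varepsilon}}.
$$
\end{theorem}

Taking logarithms, the two theorems say that
$$
\bigl|\log g(n)-\log(n-3)!\bigr|\le\left(\tfrac12+o(1)\right)\log n.
$$
In particular $g(n)=o((n-2)!)$ and $(n-4)!=o(g(n))$, and the conjecture of
Castillo and Ferroni is false. We do not determine the exact power of $n$: the
two bounds still differ by a factor $n^{1+o(1)}$.

\subsection*{Proof strategy}

A facet with primitive integer normal $a$ has area at least
$\norm a_2/(n-1)!$, and distinct facets have distinct normals. This principle
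goes back to Andrews \cite{Andrews}, and \eqref{eq:FKR} is obtained by
combining it with the coordinate projections of the polytope. We combine it
instead with a flux estimate. For a smooth product weight, the divergence of
the weighted radial field is governed by a sum of independent centered
variables. The flux through the boundary of a convex body is therefore
$O(\sqrt n)$ rather than $O(n)$; compare Nazarov's work on Gaussian perimeter
\cite{Nazarov}. The Santal\'o inequality shows that almost every facet carries
flux at least $cn^2/(n-1)!$, and Theorem~\ref{thm:upper} follows.

The lower bound starts from the idea of Castillo and Ferroni: lift a staircase
triangulation, and write the heights with auxiliary $0/1$ digits. In their
construction the digits have the same coefficients in all the counted facets,
so each digit costs a factor $n$. We make these coefficients vary. We first
coarsen the triangulation, so that a cell becomes a chain of small products of
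two simplices. Each product is subdivided by a transportation problem, whose
cells are trees or have one cycle. A cycle imposes one linear equation on the
auxiliary coefficients, and there are about $n$ places to put it. A facet
arises when the chosen cycles determine all the coefficients up to scale.

Three losses remain. A factor $n$ is lost because there is one equation fewer
than there are auxiliary coordinates. A factor $n^{3/2}$ comes from the range
of the heights, which we reduce from $n^2$ by making them nearly constant on a
typical cell. Another factor $n$ pays for coefficients large enough to exclude
accidental cycles.

Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper}.
Section~\ref{sec:reduction} describes the construction and derives
Theorem~\ref{thm:lower} from three propositions, which are proved in
Sections~\ref{sec:frames}, \ref{sec:core}, and~\ref{sec:digit}. Two elementary
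sampling lemmas are proved in Appendix~\ref{sec:sampling}.

\section{Staircases and basic inputs}

We write $[k]=\{1,\dots,k\}$, and $\log$ is the natural logarithm. The letters
$c,C$ stand for positive absolute constants whose values may vary. From
Section~\ref{sec:reduction} on, an integer $b$ is fixed and $n\to\infty$. The
symbols $O(\cdot)$ and $o(\cdot)$ may depend on $b$, but $c$ and $C$ do not.

Let $F$ be a facet of a full-dimensional lattice polytope in $\R^n$, with
primitive integer outer normal $a_F$. The lattice $a_F^\perp\cap\Z^n$ has
covolume $\norm{a_F}_2$, so
\begin{align}\label{eq:area}
\cH^{n-1}(F)\ge\frac{\norm{a_F}_2}{(n-1)!}.
\end{align}
We use the functional Santal\'o inequality of Artstein-Avidan, Klartag, and
Milman \cite{AKM}, in the form given by Lehec \cite[Theorem~2]{Lehec}.

\begin{lemma}[Functional Santal\'o inequality]\label{lem:santalo}
Let $f_1,f_2\ge0$ be Borel functions on $\R^n$ with
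$f_1(x)f_2(y)\le e^{-\ip xy}$ for all $x,y$. If the barycenter of $f_1$ is the
origin, then $\int f_1\int f_2\le(2\pi)^n$.
\end{lemma}

A \emph{staircase} in $[a]\times[a']$ is the set of points of a monotone
lattice path from $(1,1)$ to $(a,a')$. Regarded as a set of edges, it is a
spanning tree of $K_{a,a'}$. An \emph{equality set} of a real matrix
$(\psi_{ij})$ is the set of pairs at which equality holds in some valid system
of inequalities $\alpha_i+\alpha'_j\le\psi_{ij}$. The matrix is \emph{strictly
Monge} if
$$
\psi_{ij}+\psi_{i'j'}-\psi_{ij'}-\psi_{i'j}<0\quad(i<i',\ j<j').
$$
We call the left side a \emph{mixed difference}. The next lemma restates
standard facts about products of two simplices \cite[Section~6.2]{DRS}.

\begin{lemma}[Staircases]\label{lem:monge}
\emph{(i)} If $\psi$ is strictly Monge, then every equality set lies in a
staircase, and every staircase is an equality set.

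\emph{(ii)} For any $\psi$, consider the equality sets that are connected
spanning subgraphs of $K_{a,a'}$. Their numbers of spanning trees add up to at
least $\binom{a+a'-2}{a-1}$.
\end{lemma}

In (ii), these equality sets are the maximal cells of a regular subdivision of
the product. The binomial coefficient is the normalized volume of the product,
and each spanning tree is a simplex of normalized volume one.

Part (i) of the last input is the regular mixed subdivision used by Huber and
Sturmfels \cite{HS}. Part (ii) is a case of the addition rule for polymatroids
\cite[Chapter~44]{Schrijver}.

\begin{lemma}[Minkowski sums]\label{lem:minkowski}
\emph{(i)} Let $P_1,\dots,P_k\subset\R^k$ be polytopes and let
$\ell_1,\dots,\ell_k$ be affine functions. For $\sigma\in\R^k$, let
$F_i(\sigma)$ be the face of $P_i$ minimizing $\ip\sigma\cdot+\ell_i$. Suppose
that $\dim\sum_iF_i(\sigma)=\sum_i\dim F_i(\sigma)$ for all $\sigma$. Then the
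coefficient of $\mu_1\cdots\mu_k$ in $\vol(\sum_i\mu_iP_i)$ is the sum of
$\vol(\sum_iF_i(\sigma))$ over those $\sigma$ for which every $F_i(\sigma)$ is
an edge.

\emph{(ii)} Let $\Delta_i$ be the convex hull of the $0/1$ vectors with $k_i$
ones, all in $H_i\subset[K]$, where $k_i\le|H_i|$. For $\mu_i\ge0$ put
$\operatorname{rk}(I):=\sum_i\mu_i\min\{|I\cap H_i|,k_i\}$. Then
$\sum_i\mu_i\Delta_i$ consists of all $y\in\R^K$ such that
$\sum_{j\in I}y_j\le\operatorname{rk}(I)$ for every $I\subset[K]$, with
equality for $I=[K]$.
\end{lemma}

\section{The upper bound}\label{sec:upper}

The notation of this section is not used later. We may assume that $n$ is
large. Let $P\subset[0,1]^n$ be a full-dimensional $0/1$-polytope. A lattice
triangulation of $P$ has at most $n!\vol P$ simplices, so
$f_{n-1}(P)\le(n+1)!\vol P$. We may therefore assume that $\vol P\ge n^{-4}$.
The volume of a convex body is at most its inradius times its surface area,
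and the surface area of $P$ is at most $2n$. Hence $P$ contains a ball of
radius $n^{-5}/2$.

We need a partition of unity on $[0,1]$ with little mass outside this
interval. Choose $J$ with $n\le2^J<2n$, and take the nodes
$$
-2^{-J},\quad0,\quad1,\quad1+2^{-J},\qquad2^{-k},\quad1-2^{-k}\quad(1\le k\le J).
$$
For each node $j\in[0,1]$, let $\Lambda_j$ be the piecewise linear hat
function which is $1$ at $j$ and $0$ at the other nodes. Put
$\varphi_j:=\sin^2(\pi\Lambda_j/2)$ and $p_j:=\int\varphi_j$. The functions
$\varphi_j$ are $C^1$ and sum to $1$ on $[0,1]$, and the support of
$\varphi_j$ has length $2p_j$. Neighboring gaps between nodes differ by a
factor of at most two. Consequently
\begin{align}\label{eq:partition}
(\varphi_j')^2\le\frac{C\varphi_j}{p_j^2},\qquad p_j\ge\frac1{2n},\qquad
\sum_jp_j\le1+\frac1n,\qquad\sum_j\sqrt{p_j}\le C.
\end{align}
For $\bj=(j_1,\dots,j_n)$ define
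$$
W_\bj(x):=\prod_i\varphi_{j_i}(x_i),\qquad p_\bj:=\prod_ip_{j_i},\qquad
m_\bj:=\int_PW_\bj.
$$
We discard the indices with $m_\bj=0$, for which $W_\bj$ vanishes on $P$. Let
$g_\bj\in\operatorname{int}P$ be the barycenter of $W_\bj\one_P$, and put
$h_\bj(a):=\max_{x\in P}\ip a{x-g_\bj}\ge0$. Finally, let $w_\bj(F)$ be the
mean of $W_\bj$ over the facet $F$, so that $\sum_\bj w_\bj(F)=1$.

\begin{proposition}[Flux]\label{prop:flux}
For every $\bj$,
\begin{align}
\sum_Fw_\bj(F)h_\bj(a_F)&\le C\sqrt n\,(n-1)!\,p_\bj,\label{eq:flux}\\
\sum_Fw_\bj(F)&\le Cn^7(n-1)!\sqrt{m_\bj p_\bj}.\label{eq:light}
\end{align}
\end{proposition}

\begin{proposition}[Short normals]\label{prop:normals}
If $R\ge n$, then at most $(4\pi R)^n/(n!\,m_\bj)$ vectors $a\in\Z^n$ satisfy
$h_\bj(a)\le R$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Call $\bj$ \emph{heavy} if $m_\bj\ge e^{-An}$ and \emph{light} otherwise. By
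\eqref{eq:partition}, $\sum_\bj\sqrt{p_\bj}\le C^n$. So \eqref{eq:light} lets
us fix an absolute constant $A$ for which
\begin{align}\label{eq:light-total}
\sum_F\sum_{\bj\text{ light}}w_\bj(F)\le2^{-n}(n-1)!.
\end{align}
There are at most $e^{An}$ heavy indices, because $\sum_\bj m_\bj\le1$. Call
$F$ \emph{exceptional} if $h_\bj(a_F)\le\delta n^2$ for some heavy $\bj$.
Proposition~\ref{prop:normals} bounds the number of exceptional facets by
$(4\pi e^{2A+1}\delta n)^n$. This is at most $(n/10)^n$ for a suitable
absolute $\delta>0$.

Since $\sum_\bj p_\bj\le(1+1/n)^n\le e$, summing \eqref{eq:flux} gives
$$
\delta n^2\sum_{F\text{ not exceptional}}\ \sum_{\bj\text{ heavy}}w_\bj(F)
\le C\sqrt n\,(n-1)!.
$$
Together with \eqref{eq:light-total}, this shows that
$$
f_{n-1}(P)\le(n/10)^n+2^{-n}(n-1)!+C\frac{(n-1)!}{n^{3/2}}
\le C\frac{n!}{n^{5/2}}.
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flux}]
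Let $X$ have density $W_\bj/p_\bj$. Let $\one_P$ also denote the indicator of
$\{X\in P\}$, an event of probability $q:=m_\bj/p_\bj$. Put
$$
Y_i:=\frac{X_i-\E X_i}{p_{j_i}},\qquad
Z_i:=p_{j_i}\frac{\varphi_{j_i}'(X_i)}{\varphi_{j_i}(X_i)}.
$$
The pairs $(Y_i,Z_i)$ are independent and centered, $|Y_i|\le2$, and
$\E Z_i^2\le C$. Integration by parts gives $\E Y_iZ_i=-1$. With
$\bar y_i:=\E[\one_PY_i]/q$, we have
$$
\frac1{p_\bj}\int_P\operatorname{div}\bigl((x-g_\bj)W_\bj\bigr)
=\E\Bigl[\one_P\sum_i(1+Y_iZ_i)\Bigr]-\sum_i\bar y_i\,\E[\one_PZ_i].
$$
The first term is at most $C\sqrt n$ by the Cauchy--Schwarz inequality. By
Bessel's inequality, both $\sum_i(\E[\one_PY_i])^2$ and
$\sum_i(\E[\one_PZ_i])^2$ are at most $Cq$. The second term is therefore at
most $C$ in absolute value. On the other hand, the divergence theorem and
\eqref{eq:area} give
$$
\int_P\operatorname{div}\bigl((x-g_\bj)W_\bj\bigr)
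=\sum_F\frac{h_\bj(a_F)}{\norm{a_F}_2}\int_FW_\bj
\ge\frac1{(n-1)!}\sum_Fw_\bj(F)h_\bj(a_F).
$$
This proves \eqref{eq:flux}.

Now replace $g_\bj$ by the center of an inscribed ball of radius $n^{-5}/2$.
The divergence theorem yields
$$
\frac{n^{-5}}2\int_{\partial P}W_\bj
\le nm_\bj+\sum_i\frac{p_\bj}{p_{j_i}}\E[\one_P|Z_i|]
\le Cn^2\sqrt{m_\bj p_\bj}.
$$
Every facet has area at least $1/(n-1)!$, and \eqref{eq:light} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:normals}]
Since $W_\bj\le1$, Lemma~\ref{lem:santalo} applies to
$f_1=(W_\bj\one_P)(\cdot+g_\bj)$ and $f_2=e^{-h_\bj}$. Hence
$$
n!\vol\{h_\bj\le1\}=\int e^{-h_\bj}\le(2\pi)^n/m_\bj.
$$
The function $h_\bj$ is subadditive and $h_\bj(v)\le\norm v_1$. So the unit
cubes centered at the vectors to be counted all lie in $\{h_\bj\le2R\}$.
Comparing volumes finishes the proof.
\end{proof}

\section{The lower bound reduced to local cells}\label{sec:reduction}

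Fix a large even integer $b$ and put $K:=4b^2$. Define
\begin{gather*}
D:=\lceil e^{(\log n)^{1/3}}\rceil,\qquad D_0:=\lfloor D/(\log n)^2\rfloor,
\qquad S:=D^5,\\
\theta_j:=(4SD)^j\quad(j\in[K]),\qquad\Theta:=(4SD)^{K+2},\qquad
u:=3\lceil ne^{(\log n)^{3/4}}\rceil,\qquad X:=S^6u.
\end{gather*}
Let $U=2^{J-2}$ be the least power of two with $U\ge\Theta^8$. Let $M=b^r$ be
the least power of $b$ with $M\ge S^4n^{3/2}$, and put $p:=rK$. Let $L_1$ be
the least integer such that $D_0^{L_1-1}\ge100X$ and $4$ divides
$n-p-3J-L_1$. Put $L:=3J+L_1$, so that $n=2m+p+L$ with $m$ even. Then
$p=O(\log n)$, $L=O((\log n)^{2/3})$, and
\begin{align}\label{eq:sizes}
D^J,\ L^L=n^{o(1)},\qquad X,\ D^L=n^{1+o(1)},\qquad M=n^{3/2+o(1)},\qquad
6^LS^3n=o(u).
\end{align}
We shall construct a random set $V$ of points
$$
(x,x',y,z)\in\{0,1\}^m\times\{0,1\}^m\times\{0,1\}^p\times\{0,1\}^L.
$$
The vector $y$ encodes a height $h(x,x')$, and $z$ encodes small corrections
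to it.

\subsection*{Heights and frames}

Group the coordinates of $x$ into $m/2$ pairs. Give the states $00,11,10,01$
of a pair the ranks $0,0,1,2$, respectively. The \emph{rank} $\rho(x)$ is the
sum of the ranks of the pairs, and $\rho_0(x)$ is the number of pairs of rank
zero. The rank of $x'$ is its number $|x'|$ of ones.

Let $\Lambda$ be the lattice generated by $(S,1)$ and $(-1,S)$. The
$\Lambda$-translates of the square $\{0,\dots,S-1\}^2$ and of the point
$(S,0)$ partition $\Z^2$; this is the Pythagorean tiling. Put $\omega(i,j):=0$
if $\{i,i+1\}\times\{j,j+1\}$ lies in one tile, and $\omega(i,j):=1$
otherwise. Each coordinate vector generates the group $\Z^2/\Lambda$, which
has order $S^2+1$. So along every horizontal or vertical line, $\omega$ has
period $S^2+1$ and the same mean $\bar\omega$. From now on, a \emph{tile} is
the nonempty intersection of one of these tiles with $\{0,\dots,m\}^2$. With
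$A:=\lfloor2m(\bar\omega+8S^2)\rfloor$, define
\begin{align*}
\phi(k,l)&:=-\sum_{0\le i<k}\ \sum_{0\le j<l}\omega(i,j)-4S^2(k^2+l^2),\\
h(x,x')&:=\phi(\rho(x),|x'|)+A\bigl(\rho_0(x)+|x'|-m/2\bigr).
\end{align*}

A \emph{chain} $x_0,\dots,x_m$ starts at a point of rank zero and raises the
rank of one pair by one at each step. A chain $x'_0,\dots,x'_m$ starts at the
origin and changes one zero to a one at each step. There are $m!$ chains of
either kind, and each is an affine basis of $\R^m$.

A monotone lattice path from $(0,0)$ to $(m,m)$ meets each tile that it visits
in a subpath. We call the bounding box of this subpath a \emph{rectangle}. A
\emph{frame} $\cF$ consists of one chain of each kind and the sequence of
rectangles of some path. The \emph{rows} and \emph{columns} of a rectangle $R$
are the points $x_k$ and $x'_l$ with $(k,l)\in R$. If there are $a$ rows and
$a'$ columns, put
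$$
|R|:=a+a'-1,\qquad N_R:=\binom{a+a'-2}{a-1},\qquad N_\cF:=\prod_RN_R.
$$
We call $|R|$ the \emph{size} of $R$. Exactly $N_\cF$ paths have the
rectangles of $\cF$, so $\sum_\cF N_\cF=(2m)!$. A rectangle is \emph{large} if
$a,a'\ge D^4$. A frame is \emph{good} if its large rectangles have total size
at least $(1-1/K)n$, and $|h(x_k,x'_l)|<M/4$ at every point $(k,l)$ of its
rectangles.

\begin{proposition}[Frames]\label{prop:frames}
\emph{(i)} The sum of $N_\cF$ over the good frames is at least $(2m)!/2$.

\emph{(ii)} Fix a frame. Let $\alpha,\alpha'$ be affine functions such that
$$
|\alpha(x_k)+\alpha'(x'_l)-h(x_k,x'_l)|\le\frac1{12S}
$$
at every point $(k,l)$ of its rectangles. Then
$\alpha(x)+\alpha'(x')\le h(x,x')-\frac12$ for all other pairs
$x,x'\in\{0,1\}^m$.
\end{proposition}

\subsection*{The vertex set}

The coordinates of $y$ are indexed by pairs $(i,j)$, with a \emph{level}
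$0\le i<r$ and $j\in[K]$. The vector $z$ has $3J$ \emph{scale coordinates}
$(j,i)$, where $0\le j<J$ and $i\in[3]$, and $L_1$ \emph{noise coordinates}.
One noise coordinate is denoted by $*$, and $\Z^{L_1}$ is identified with the
integer vectors supported on the noise coordinates. For an integer
$0\le N<4U$, let $\bin(N)\in\{0,1\}^L$ have the $j$th binary digit of $N$ at
$(j,1)$ and zeros elsewhere.

All random choices below are independent. Each tile receives a uniform
\emph{color} in $\{0,\dots,D-1\}$ and a uniform \emph{half} $H\subset[K]$ of
size $K/2$. It also receives a \emph{type}. For each coordinate $q\ne*$ of
$z$, it is a \emph{core tile of type $q$} with probability $1/(KL)$. With the
remaining probability it is a \emph{digit tile}. A rectangle inherits these
attributes from its tile.

The rows and columns of a tile $T$ are all points $x$ and $x'$ whose ranks lie
in the first and second projection of $T$, respectively. Both are called
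\emph{lines}, and a line is always considered together with its tile. The
\emph{index} $\iota_\lambda\in\{0,\dots,S-1\}$ of a line $\lambda$ is its rank
minus the least rank in that projection. Put $H_\lambda:=H$ for rows and
$H_\lambda:=[K]\setminus H$ for columns.

The mixed differences of $\phi$ vanish on $T$. So $h(x,x')=h_T(x)+h_T(x')$ for
its rows and columns, where we take $h_T=0$ on the columns of index zero. Put
$v_\lambda:=h_T(\lambda)+M/2$, and discard the lines with
$v_\lambda\notin[0,M)$. Every column has $|h_T|\le CS^3m<M/4$. Hence no line
of a rectangle of a good frame is discarded.

Write $v_\lambda=\sum_{i<r}v_{\lambda,i}b^i$ in base $b$. A \emph{word} for
$\lambda$ is a vector $y\in\{0,1\}^p$, with $y_{ij}=0$ for
$j\notin H_\lambda$, such that
\begin{align}\label{eq:word}
\sum_jy_{ij}=b^2+v_{\lambda,i}+w_i-bw_{i+1}\quad(0\le i<r)
\end{align}
for some \emph{carries} $w_0,\dots,w_{r-1}\in\{0,1\}$, with $w_r:=0$. The word
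determines its carries.

Each line now gets a set of \emph{options}. An option $o$ has a word $y_o$ and
an integer \emph{position} $\pi_o$. The set $V$ consists of the points
$$
(x,\ x',\ y_o+y_{o'},\ z(o,o')),
$$
where $o$ and $o'$ are options of a row $x$ and a column $x'$ of the same
tile. The options and the vectors $z(o,o')$ depend on the type of the tile.

\smallskip
\emph{Digit tiles.} The options of a line are all its words. The
\emph{residue} of $\lambda$ is
$$
\kappa_\lambda:=2S\cdot\text{color}+\iota_\lambda
+S\one_{\{\lambda\text{ is a column}\}}\in[0,2SD),
$$
and the \emph{key} of a word is
$\chi(y):=\sum_{i,j}\theta_jy_{ij}+\Theta\sum_iw_i<D\Theta$. Choose two uniform
bijections from $\{0,\dots,S-1\}\times\{0,\dots,D\Theta-1\}$ to $[SD\Theta]$,
one for the rows and one for the columns. The position of an option $o$ of
$\lambda$ is the image of $(\iota_\lambda,\chi(y_o))$. Put
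$f(o):=\Theta^4\kappa_\lambda\chi(y_o)+U(1-w_0)$ and
\begin{align}\label{eq:digit-z}
z(o,o'):=\bin\bigl(f(o)+f(o')+S^7(\pi_o-\pi_{o'})^2\bigr)+\xi(o,o'),
\end{align}
where the vectors $\xi(o,o')$ are uniform in $\{0,1\}^{L_1}$.

\smallskip
\emph{Core tiles of type $q$.} Fix one word without carries for each line; all
options of the line use this word. A column has one option, which lies in
\emph{band} $\nu=1+(\iota_\lambda\bmod D)$. A row has an option in band
$\ell=\iota_\lambda\bmod D$. If this band is $0$, the row has a second option,
in band $\ell=D$. The position of an option is $S$ times its band plus
$\iota_\lambda$. Define
$$
(\beta_q,\gamma_q):=
\begin{cases}
(e_q,\ 1)&\text{if }q=(0,i),\\
(e_q-e_{(j-1,2)}-e_{(j-1,3)},\ 2^j)&\text{if }q=(j,i),\ j\ge1,\\
(e_q-e_{(0,3)},\ 0)&\text{if $q$ is a noise coordinate.}
\end{cases}
$$
Choose a uniform sign $\varsigma$ and a uniform $\Gamma\in\Z^{L_1}$ with
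$\norm\Gamma_\infty\le D/4$. Let $\xi(0,\nu)$ and $\xi(D,\nu)$ be the positive
and negative parts of $\varsigma\beta_q$. For $0<\ell<D$, let
$\xi(\ell,\nu)\in\{0,1\}^{L_1}$ have a one at the noise coordinate $i$ exactly
when $\ell\le3|\Gamma_i|$ and $(\nu-\ell-\frac12)\Gamma_i>0$. For an option
$o$ in band $\ell$ of a row of index $\iota$, and a column option $o'$ in band
$\nu$, put
\begin{align}\label{eq:core-z}
z(o,o'):=\bin\bigl(&2U-\gamma_q\one_{\{\ell\in\{0,D\}\}}
+S^3\iota\one_{\{\ell=D\}}\\
&+(\pi_o-\pi_{o'})^2+S^7(\nu-\ell)(\nu-\ell-1)\bigr)+\xi(\ell,\nu).\notag
\end{align}
If $q=(j,1)$, then in this tile $\bin$ writes the $j$th digit at $(j,2)$
instead of $(j,1)$.

\smallskip
In \eqref{eq:digit-z} and \eqref{eq:core-z}, the argument of $\bin$ lies in
$[0,4U)$, and $\xi$ vanishes on the coordinates used by $\bin$. Thus
$V\subset\{0,1\}^n$.

\subsection*{Coefficients and cells}

We call $t\in\Z^L$ \emph{admissible} if it satisfies three conditions:
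\begin{itemize}
\item $t_*$ is a prime in $[X,2X]$;
\item the other noise coordinates lie in $\{3,6,\dots,3t_*\}$;
\item each $t_{(j,i)}$ is a multiple of $3$ in $[2^ju,2^ju+u/(10J)]$.
\end{itemize}
Admissible vectors are positive and primitive, so no two are proportional.
They satisfy
\begin{align}\label{eq:bin}
N\le\ip t{\bin(N)}/u\le N+\tfrac1{10},\qquad
|\ip t{\beta_q}|\le6X,\qquad
0\le\ip t\xi/u\le6LS^6\quad(\xi\in\{0,1\}^{L_1}).
\end{align}
Let $\cT$ be the set of admissible $t$ for which every integer $N$ with
$|N|\le6LX$ equals $\ip t\Gamma$ for some $\Gamma\in\Z^{L_1}$ with
$\norm\Gamma_\infty\le4LD_0$.

Every $s\in\R^p$ can be written uniquely as
$$
s_{ij}=Ub^i+\sigma_{ij}+\sum_{k\le i}b^{i-k}\tau_k,\qquad\sigma_{i1}=0.
$$
We call $s$ admissible if $\norm\sigma_1+\norm\tau_1\le\Theta^6$. By
\eqref{eq:word}, a word $y$ for $\lambda$ satisfies
\begin{align}\label{eq:word-cost}
\ip sy-Uw_0=\ip\sigma y+\ip\tau w+Uv_\lambda
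+\sum_i\tau_i\lfloor v_\lambda/b^i\rfloor+C_s,
\end{align}
where $C_s$ depends only on $s$.

Given $s$ and $t$, the \emph{cost} of a pair of options is
$$
\psi(o,o'):=\ip s{y_o+y_{o'}}+\ip t{z(o,o')}/u.
$$
Fix a good frame and one of its rectangles $R$. Suppose that real numbers
$\alpha_k,\alpha'_l$ satisfy $\alpha_k+\alpha'_l\le\psi(o,o')$ for all
$(k,l)\in R$, all options $o$ of $x_k$, and all options $o'$ of $x'_l$. The
pairs $(o,o')$ with equality are the edges of a bipartite multigraph on the
lines of $R$. If this multigraph is connected, we call it a \emph{cell}. If a
cell has exactly one cycle, its \emph{cycle vector}
$(\eta,\zeta)\in\Z^p\times\Z^L$ is the alternating sum of the vectors
$(y_o+y_{o'},z(o,o'))$ around the cycle. It is defined up to sign, and
\begin{align}\label{eq:cycle}
\ip s\eta+\ip t\zeta/u=0.
\end{align}

\begin{lemma}[Gluing]\label{lem:gluing}
Let $s,t$ be admissible, and choose a cell in every rectangle of a good frame.
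Suppose that $p+L-1$ of the cells have exactly one cycle, and that their cycle
vectors are linearly independent. Then $\conv V$ is full dimensional, and the
points of $V$ given by the edges of the cells form the vertex set of a facet.
This facet determines the frame, the cells, $s$, and $t$.
\end{lemma}

\begin{proof}
Put $U':=U+\sum_i\tau_ib^{-i}\ge U/2$. A row $x$ and a column $x'$ of one tile
satisfy $v_x+v_{x'}=h(x,x')+M$. In the bands $0$ and $D$ of a core tile,
$|\ip t\xi/u-\gamma_q|\le6S^6$. So \eqref{eq:digit-z}--\eqref{eq:word-cost}
give a number $C'$ such that
\begin{align}\label{eq:approx}
|\ip sy+\ip tz/u-U'h(x,x')-C'|\le\Theta^7\quad\text{for all }(x,x',y,z)\in V.
\end{align}

Each rectangle after the first shares exactly one chain point with the earlier
ones. Within a rectangle we may add a constant to all $\alpha_k$ and subtract
it from all $\alpha'_l$. Hence the numbers defining the cells can be made to
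agree at the shared points. They then extend to affine functions $\alpha$ and
$\alpha'$. Put
$$
\Phi(x,x',y,z):=\ip sy+\ip tz/u-\alpha(x)-\alpha'(x').
$$
On the points of $V$ that come from the rectangles, $\Phi$ is nonnegative and
vanishes exactly on the cells.

On a rectangle, $\alpha+\alpha'-U'h-C'$ is a function of the row plus a
function of the column. By \eqref{eq:approx} its absolute value is at most
$\Theta^7$ on the edges of a connected graph, hence at most $2S\Theta^7$ on
the whole rectangle. After division by $U'$, Proposition~\ref{prop:frames}(ii)
applies. It gives $\Phi\ge U'/2-\Theta^7>0$ at all remaining points of $V$.
Also $\Phi$ does not vanish on all of $V$, since a frame has rectangles with
more pairs than can be tight, or else $V$ has points from other good frames;
the latter is always the case, as permuting the coordinates of $x'$ preserves
goodness.

Let $\Phi'$ be any affine function vanishing on the cells. Its $(y,z)$-part
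annihilates the cycle vectors, so it is a multiple of $(s,t/u)$. Subtracting
that multiple of $\Phi$ leaves an affine function of $(x,x')$. It vanishes on
the edges of a connected graph spanning both chains, and is therefore zero.
So the cells span a hyperplane, and $\Phi$ defines a facet of the
full-dimensional polytope $\conv V$.

Distinct pairs of options give distinct points of $V$. Thus the vertex set of
the facet determines the frame and the cells. It determines $(s,t)$ up to
scale, and admissibility fixes the scale.
\end{proof}

Fix a good frame, and divide its large rectangles into classes. Core
rectangles are classified by type, and digit rectangles by color and half. We
call the attributes of the tiles \emph{balanced} if the total size of each
class is within $n^{2/3}$ of its mean. Since $|R|\le2S$, Hoeffding's
inequality shows that this has probability $1-o(1)$. In the next two
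propositions, the frame and a balanced choice of attributes are fixed.

\begin{proposition}[Core estimate]\label{prop:core}
The cells of the core rectangles do not depend on $s$, and their cycles have
$\eta=0$. Let $G_{\rm core}(t)$ count the choices of a cell in every core
rectangle such that $L-1$ cells have exactly one cycle, their vectors $\zeta$
are linearly independent, and the other cells are trees. Then
$$
\sum_{t\in\cT}\E G_{\rm core}(t)\ge n^{L-2-o(1)}\prod_{R\text{ core}}N_R.
$$
\end{proposition}

\begin{proposition}[Digit estimate]\label{prop:digit}
For $t\in\cT$, let $G_{\rm dig}(t)$ count the choices of an admissible $s$ and
a cell in every digit rectangle such that $p$ cells have exactly one cycle,
their vectors $\eta$ are linearly independent, and the other cells are trees.
Then, with $c$ independent of $b$,
$$
\E G_{\rm dig}(t)\ge\frac{c^rn^p}M\prod_{R\text{ digit}}N_R.
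$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemma~\ref{lem:gluing}, every outcome satisfies
$$
g(n)\ge\sum_{\cF\text{ good}}\ \sum_{t\in\cT}G_{\rm core}(t)G_{\rm dig}(t).
$$
Given the attributes, the two factors depend on disjoint sets of tiles and are
independent. Take expectations and use Propositions~\ref{prop:frames}(i),
\ref{prop:core}, and~\ref{prop:digit}. Since $n!\le(2m)!\,n^{p+L}$, we obtain
$$
g(n)\ge(2m)!\,n^{p+L-2-o(1)}\frac{c^r}M\ge c^r\,\frac{n!}{n^{7/2+o(1)}}.
$$
Finally $c^r=M^{\log c/\log b}\ge n^{-\varepsilon/2}$ if $b$ is chosen large
enough.
\end{proof}

\section{Frames}\label{sec:frames}

We need some facts about random paths, which are proved in
Appendix~\ref{sec:sampling}. A \emph{run} of a path is a sequence of
consecutive steps in one direction.

\begin{lemma}[Random paths]\label{lem:paths}
Each of the following holds with probability $1-o(1)$.

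\emph{(i)} A uniform monotone path from $(0,0)$ to $(m,m)$ stays in
$|k-l|\le\sqrt m\log m$ and has no run longer than $(\log m)^2$. A uniform
chain satisfies $|\rho_0(x_k)-(m-k)^2/(2m)|\le\sqrt m\log m$ for all $k$.

\emph{(ii)} Uniformly for $D^4\le a,a'\le S+1$, a uniform staircase in
$[a]\times[a']$ stays in $|i/a-j/a'|\le D^{-3/2}$ and has no run longer than
$D^{3/2}$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:frames}]
Periodicity gives
\begin{align}\label{eq:periodic}
\Bigl|\sum_{0\le j<l}\omega(k,j)-\bar\omega l\Bigr|\le S^2,
\end{align}
and likewise with the coordinates exchanged.

(i) Uniform chains and a uniform path produce $\cF$ with probability
$N_\cF/(2m)!$. Suppose that the events of Lemma~\ref{lem:paths}(i) hold. At
every point of a rectangle $|k-l|\le2\sqrt m\log m$, and so
$$
h(x_k,x'_l)=-(\bar\omega+8S^2)k^2+A\frac{k^2}{2m}+O(S^2m^{3/2}\log m)=o(M).
$$
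Any $S$ consecutive points of the path meet $O(1)$ tiles, so there are
$O(m/S)$ rectangles. A rectangle that is not large has size
$O(D^4(\log m)^2)$. These rectangles have total size $o(n)$, and the frame is
good.

(ii) Put $\tilde\alpha(x):=\alpha(x)-A(\rho_0(x)-m/2)$ and
$\tilde\alpha'(x'):=\alpha'(x')-A|x'|$. If $x,x'$ have ranks $k,l$, then
$h(x,x')-\alpha(x)-\alpha'(x')$ equals
\begin{align}\label{eq:brackets}
[\phi(k,l)-\tilde\alpha(x_k)-\tilde\alpha'(x'_l)]
+[\tilde\alpha(x_k)-\tilde\alpha(x)]+[\tilde\alpha'(x'_l)-\tilde\alpha'(x')].
\end{align}
Take a path with the given rectangles, and let it step from $(i,l_i)$ to
$(i+1,l_i)$. By hypothesis,
$\delta_i:=\tilde\alpha(x_{i+1})-\tilde\alpha(x_i)$ is within $1/(6S)$ of
$$
\phi(i+1,l_i)-\phi(i,l_i)=-\sum_{0\le j<l_i}\omega(i,j)-4S^2(2i+1).
$$
Since $l_i\le l_{i+1}$, \eqref{eq:periodic} gives $\delta_0\le-1$ and
$\delta_{i+1}\le\delta_i-1$.

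The function $\tilde\alpha-\tilde\alpha(x_0)$ is a sum of functions of the
pairs. If a pair moves at steps $i<i'$, its three states in the chain
contribute $0$, $\delta_i$, and $\delta_i+\delta_{i'}$. Because $\alpha$ is
affine, its fourth state contributes $2\delta_i+\delta_{i'}-2A\le-1$. Thus
$\tilde\alpha(x)-\tilde\alpha(x_0)$ is at most a sum of $k$ distinct
increments, minus the number of pairs in their fourth state. It follows that
the second bracket in \eqref{eq:brackets} is at least $1$ unless $x=x_k$. The
increments of $\tilde\alpha'$ also decrease by at least $1$ at each step. So
the third bracket is at least $1$ unless $x'=x'_l$.

It remains to show that the first bracket is at least $\frac12$ when $(k,l)$
lies in no rectangle. The two sides of the path are treated alike. So let the
last point of the path at height $l$ be $(k_0,l)$, with $k_0<k$. Summing the
increments from $k_0$ to $k$ shows that the bracket is at least
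$$
Y-\frac{2(k-k_0)+1}{12S},\qquad
Y:=\sum_{k_0\le i<k}\ \sum_{l\le j<l_i}\omega(i,j).
$$
If $Y=0$, then one tile contains the path points $(k_0,l)$ and $(k,l_{k-1})$,
and $(k,l)$ lies in its rectangle. Hence $Y\ge1$. Among any $S$ consecutive
values $\omega(i,l)$ there is a one, so $Y\ge\lfloor(k-k_0)/S\rfloor$. These
two bounds give $k-k_0\le2SY$, and the bracket is at least $Y/2$.
\end{proof}

\section{Core tiles}\label{sec:core}

Choose two options for one line $\lambda$ of a rectangle $R$, and one option
for every other line. Suppose that the row options have distinct positions,
and likewise the column options, and order them by position. A staircase on
these options is a \emph{flip}, with \emph{split line} $\lambda$. As a
multigraph on the lines it is connected and has exactly one cycle, which is
the path in the staircase between the two options of $\lambda$. Put
$\wt(\lambda):=|R|/a$ for a row and $\wt(\lambda):=|R|/a'$ for a column. The
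chosen options then carry exactly $\wt(\lambda)N_R$ flips.

\begin{lemma}[Tree cells]\label{lem:trees}
Suppose that every cell of $R$ uses at most $a+a'+1$ options, and that $\psi$
is strictly Monge on these options. Then every cell is a tree or a flip. If
$k$ flips are cells, then at least $N_R-2Sk$ cells are trees.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:monge}(i), a cell lies in a staircase on the options it
uses. So it has at most $a+a'$ edges, with equality only for a flip. A flip
has at most $2S$ spanning trees. Now apply Lemma~\ref{lem:monge}(ii) to the
matrix of minimal costs between rows and columns.
\end{proof}

A \emph{random admissible vector} is obtained by choosing first $t_*$, and
then the other coordinates, uniformly and independently from their allowed
values. The next lemma is proved in Appendix~\ref{sec:sampling}.

\begin{lemma}[Random sums]\label{lem:sums}
A random admissible vector lies in $\cT$ with probability at least $0.9$. Every
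$t\in\cT$ has the following properties.

\emph{(i)} If $\Gamma$ is uniform among the points of $\Z^{L_1}$ with
$\norm\Gamma_\infty\le D/4$, then $\Prob\{\ip t\Gamma=N\}\ge c/(DLX)$ for
every integer $N$ with $|N|\le3X$.

\emph{(ii)} If $\Gamma$ is a sum, with fixed signs, of at least $D^2$
independent uniform points of $\{0,1\}^{L_1}$, then
$\Prob\{\ip t\Gamma=N\}\le6^L/X$ for every $N$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
In a core tile the word depends only on the line, which proves the first
assertion. Let $t$ be admissible and let $R$ be a core rectangle of type $q$.

\emph{The cells.} Consider a mixed difference of $\psi$. By
\eqref{eq:core-z} and \eqref{eq:bin}, the term $(\pi_o-\pi_{o'})^2$
contributes at most $-2$, and the errors in $\bin$ contribute at most
$\frac15$. The terms $S^7(\nu-\ell)(\nu-\ell-1)$ and $\xi$ contribute nothing
if the two row options, or the two column options, lie in the same band.
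Otherwise they contribute at most $-2S^7+12LS^6<0$. All other terms cancel. So
$\psi$ is strictly Monge.

Fix numbers $\alpha'_l$. For a row of index $\iota$ with two options, let
$\mu_\ell(\iota)$ be the minimum of $\psi(o,o')-\alpha'_l$ over the columns,
where $o$ is its option in band $\ell\in\{0,D\}$. Since
$(\pi_o-\pi_{o'})^2+\frac1{10}\le S^3/4$, the quantity
$\mu_D(\iota)-\mu_0(\iota)-S^3\iota$ is within $S^3/4$ of a number independent
of $\iota$. Hence $\mu_D-\mu_0$ is strictly increasing in $\iota$. A cell
therefore has at most one split row, and Lemma~\ref{lem:trees} applies. If
there is a split row, the two-option rows of smaller index use band $D$, and
those of larger index use band $0$.

Call a flip with such a choice of options a \emph{candidate}. There are at
most $2SN_R$ candidates. A candidate is a cell exactly when $\ip t\zeta=0$.
Indeed, Lemma~\ref{lem:monge}(i) assigns numbers to its options, and this
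equation says that the two options of the split row get the same number. The
monotonicity of $\mu_D-\mu_0$ then gives strict inequality for the unused
options.

Some scale coordinate in the support of $\beta_q$ is not used by $\bin$. At
this coordinate $\zeta=\pm1$, since the two edges at any row other than the
split row cancel there. For a random admissible $t$, it follows that
\begin{align}\label{eq:accident}
\Prob\{\text{a given candidate is a cell}\}\le30J/u.
\end{align}

\emph{Regular candidates.} Call a candidate \emph{regular} if
$\nu\in\{\ell,\ell+1\}$ on all its edges. Suppose that $R$ is large, and that
a fraction $\vartheta\in[\frac14,\frac34]$ of the two-option rows use band
$0$. Rescale the ordered lists of row options and column options to $[0,1]$.
Up to errors $O(D^{-3})$, row band $\ell$ occupies
$[(\ell-1+\vartheta)/D,(\ell+\vartheta)/D]\cap[0,1]$, and column band $\nu$
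occupies $[(\nu-1)/D,\nu/D]$. By Lemma~\ref{lem:paths}(ii), most staircases on
these options are regular. There are at least $ca/D$ suitable split rows.
Hence $R$ has at least $c|R|N_R/D$ regular candidates.

Follow the cycle of a regular candidate from band $0$ to band $D$. For each
$0<\ell<D$, the column band passes from $\ell$ to $\ell+1$ exactly once, at a
row of band $\ell$. These passages contribute $3\Gamma$ to the alternating sum
of the vectors $\xi$. The split row contributes $\varsigma\beta_q$, and all
other terms cancel. Thus
$$
\zeta=3\Gamma+\varsigma\beta_q+\Pi,
$$
where $\Pi$ is the alternating sum of the vectors $\bin(\cdot)$. The vector
$\Pi$ does not depend on $\varsigma$ or $\Gamma$. The first two terms in
\eqref{eq:core-z} cancel around the cycle, and the term with $S^7$ vanishes on
it. So $|\ip t\Pi|\le4S^5u\le X$. Both $\Pi$ and $\beta_q$ vanish at $*$. Hence
$\ip t{\varsigma\beta_q+\Pi}$ is a multiple of $3$, and its absolute value is
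at most $7X$. For $t\in\cT$ and either sign $\varsigma$,
Lemma~\ref{lem:sums}(i) shows that the candidate is a cell with probability at
least $c/(DLX)$.

\emph{The count.} A \emph{selection} consists of one regular candidate in a
large rectangle $R_q$ of each type $q$. By balance,
\begin{align}\label{eq:selections}
\sum_{\text{selections}}\ \prod_q\frac1{N_{R_q}}
\ge\Bigl(\frac{cn}{KLD}\Bigr)^{L-1}.
\end{align}
Fix a selection, and delete the coordinate $*$. The vectors $\beta_q$ then
form a unitriangular matrix. By multilinearity,
$$
\sum_{(\varsigma_q)}\Bigl(\prod_q\varsigma_q\Bigr)
\det(\varsigma_q\beta_q+\Pi_q)_q=2^{L-1}\not\equiv0\pmod3.
$$
So for at least one choice of the signs, the $L-1$ cycle vectors are linearly
independent modulo $3$, whatever the vectors $\Gamma$ are. Given $t\in\cT$, the
selection therefore consists of cells with independent cycle vectors with
probability at least $(c/(DLX))^{L-1}$.

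Let $t$ be a random admissible vector. Let $Y$ be the product, over the
unselected core rectangles, of the number of tree cells divided by $N_R$.
There are at most $n$ rectangles. Lemma~\ref{lem:trees}, \eqref{eq:accident},
and \eqref{eq:sizes} give
$$
\E[Y\one_{\{t\in\cT\}}]\ge0.9-n(2S)^2\cdot30J/u\ge\tfrac12.
$$
Given $t$, the variable $Y$ is independent of the selected tiles. The interval
$[X,2X]$ contains at least $cX/\log X$ primes, so each value of $t$ has
probability at most
$$
C(\log X)X^{-L_1}(30J/u)^{3J}=X^{-L}n^{o(1)}.
$$
Combining these bounds with \eqref{eq:selections} and \eqref{eq:sizes},
$$
\frac{\sum_{t\in\cT}\E G_{\rm core}(t)}{\prod_{R\text{ core}}N_R}
\ge X^Ln^{-o(1)}\Bigl(\frac{cn}{KL^2D^2X}\Bigr)^{L-1}
=\frac{Xn^{L-1-o(1)}}{D^{2L}}=n^{L-2-o(1)}.
$$
\end{proof}

\section{Proof of the digit estimate}\label{sec:digit}

We first choose $s$ approximately, looking only at the terms of size
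$\Theta^4$ and larger in the cost. This leaves $p$ chosen lines with two
competing words each. A flip at each of these lines then determines $s$
exactly. Throughout, lines are those of the digit rectangles of the fixed
frame.

For $\sigma\in\R^K$, a \emph{tie with label $\kappa$} is a pair
$\{j,j'\}\subset[K]$ with $\sigma_j+\kappa\theta_j=\sigma_{j'}+\kappa\theta_{j'}$,
where $\kappa\in[0,2SD)$ is an integer. The ties form a labeled graph on $[K]$.

\medskip
\paragraph{Claim 1: ties.}
All ties on a cycle of this graph have the same label.

\begin{proof}
Adding the equations around the cycle gives $\sum_jk_j\theta_j=0$, where $k_j$
is the difference of the two labels at the vertex $j$. Since $|k_j|<2SD$ and
$\theta_j=(4SD)^j$, every $k_j$ is zero.
\end{proof}

A \emph{scheme} starts with $p$ lines in large rectangles of $p$ distinct
colors. They are \emph{carry lines} $\lambda_0,\dots,\lambda_{r-1}$ and, for
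each level, a set of $K-1$ \emph{exchange lines}. The \emph{default carries}
of any line $\lambda$ are
$w_i(\lambda):=\one_{\{\kappa_\lambda<\kappa_{\lambda_i}\}}$. Let
$\Delta_{\lambda,i}\subset\R^K$ be the convex hull of the level-$i$ parts of
the words for $\lambda$ with these carries. It is a hypersimplex on
$H_\lambda$, and its coordinate sum is within $b$ of $K/4$.

The scheme also includes, for each level $i$, a vector $\sigma^0_i\in\R^K$
with first coordinate zero. We require that, for every exchange line $\lambda$
of level $i$, the face of $\Delta_{\lambda,i}$ minimizing
$\sigma^0_i+\kappa_\lambda\theta$ is an edge. Such an edge has direction
$e_j-e_{j'}$ for a tie $\{j,j'\}$ with label $\kappa_\lambda$. These $K-1$
labels are distinct. By Claim~1 the corresponding ties form a spanning tree of
$[K]$, and $\sigma^0_i$ has no other ties. The \emph{weight} of a scheme is
the product of $\wt(\lambda)$ over its $p$ lines.

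\medskip
\paragraph{Claim 2: counting schemes.}
The total weight of all schemes is at least $c^rn^p/M$.

\begin{proof}
Choose the carry lines one at a time, and then the levels one at a time. At
each stage, call a large digit rectangle and its lines \emph{available} if its
color has not been used. Since $p=o(D)$, balance shows that the available
rectangles have total size $W\ge(1-4/K)n$. Moreover their halves, weighted by
size, are asymptotically uniform. In each rectangle, the rows and the columns
both have total weight $|R|$. So the choices for each carry line have total
weight $2W\ge n$.

For level $i$, consider
$$
Z:=\sum_{\lambda\text{ available}}\wt(\lambda)\Delta_{\lambda,i},
$$
and measure its volume after deleting the first coordinate. This volume is a
homogeneous polynomial of degree $K-1$ in the weights, with coefficients
$O(1)$. The monomials in which a color is repeated contribute $O(n^{K-1}/D)$.

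For $K-1$ lines of distinct colors, apply Lemma~\ref{lem:minkowski}(i) with
the functions $\kappa_\lambda\theta$. The direction space of each minimizing
face has a basis given by a forest of ties with label $\kappa_\lambda$. By
Claim~1 the union of these forests is a forest, so the dimensions add. The
parallelepiped of a spanning tree has volume one. Hence the coefficient of the
monomial of these lines is the number of valid vectors $\sigma^0_i$. The
choices at level $i$ thus have total weight $\vol Z-o(n^{K-1})$.

By Lemma~\ref{lem:minkowski}(ii), $Z/W$ is described by a function
$\operatorname{rk}$ with $|\operatorname{rk}([K])-K/2|\le2b$. Rows and columns
use complementary halves, so $\operatorname{rk}(I)=|I|$ for $|I|\le K/5$. For
$|I|\ge4K/5$ we have $\operatorname{rk}(I)=\operatorname{rk}([K])$. For a
uniform half $H$, the standard deviation of $|I\cap H|$ is at most
$\sqrt K=2b$. So for every $I$,
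$$
\operatorname{rk}(I)\ge\min\{|I|,K/2\}-Cb.
$$

Let $y\in[0,1]^K$ have coordinate sum $\operatorname{rk}([K])$, and suppose
that at least $0.9K$ of its coordinates lie in $[0.01,0.99]$. For
$K/5\le|I|\le4K/5$ and large $b$,
$$
\sum_{j\in I}y_j\le\min\{|I|,\operatorname{rk}([K])\}-K/1000
\le\operatorname{rk}(I).
$$
The other inequalities are immediate, so $y\in Z/W$. By the local central
limit theorem for sums of uniform variables, this slice of the cube has volume
at least $c/b$. By Hoeffding's inequality, the part violating the condition on
the coordinates has volume at most $e^{-cK}$. Therefore
$\vol Z\ge cW^{K-1}/b\ge cn^{K-1}/b$. Multiplying over all stages gives total
weight at least $(cn^K/b)^r=c^rn^p/M$.
\end{proof}

\paragraph{Claim 3: live words.}
For every scheme, the vector $\sigma^0=(\sigma^0_i)_i$ is integral, and there
is $\tau^0\in\Z^r$ with $\norm{\sigma^0}_1+\norm{\tau^0}_1\le\Theta^2/2$ for
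which the following holds. Call a word for $\lambda$ \emph{live} if it
minimizes
\begin{align}\label{eq:coarse}
\ip{\sigma^0}y+\ip{\tau^0}w+\kappa_\lambda\chi(y).
\end{align}
Each line has at most two live words, and their keys are distinct. Each
rectangle has at most one line with two live words. Each exchange line has two
live words, which have the same carries and differ by its edge. The carry line
$\lambda_i$ has two live words, whose carries differ only in $w_i$.

\begin{proof}
The trees of ties show that $\sigma^0$ is integral, with entries at most
$2KSD\theta_K$ in absolute value. Let $F_\lambda(w)$ be the minimum of
$\sum_{i,j}(\sigma^0_{ij}+\kappa_\lambda\theta_j)y_{ij}$ over the words for
$\lambda$ with carries $w$. Then $|F_\lambda(w)|\le\Theta/10$. Define
$$
\tau^0_i:=-\kappa_{\lambda_i}\Theta+F_{\lambda_i}(w(\lambda_i))
-F_{\lambda_i}(w(\lambda_i)+e_i).
$$
The norm bound follows.

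With the carries fixed, the minimum of \eqref{eq:coarse} is
$F_\lambda(w)+\sum_i(\tau^0_i+\kappa_\lambda\Theta)w_i$. If
$\kappa_\lambda\ne\kappa_{\lambda_i}$, then the coefficient of $w_i$ has the
sign of $\kappa_\lambda-\kappa_{\lambda_i}$ and absolute value at least
$4\Theta/5$. So $w_i$ takes its default value in every live word. For
$\lambda=\lambda_i$, both values of $w_i$ are optimal by the choice of
$\tau^0_i$.

Given the carries, the optimal level-$i$ part is unique unless
$\kappa_\lambda$ labels a tie of $\sigma^0_i$. In that case it labels exactly
one tie, and there are at most two optimal parts. The $p$ residues of the
scheme are distinct. So a line has at most two live words, and only one unless
its residue occurs in the scheme. The lines of a rectangle have one color and
distinct residues, so at most one of these residues occurs. Finally, two live
keys differ either by $\theta_j-\theta_{j'}$ or by at least $\Theta/2$.
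\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:digit}]
Fix a scheme. For each of its $p$ lines, choose a flip on the live words of
the rectangle of that line. The vector $\eta$ of this flip is the difference
of the two live words of the split line. Let $\Delta w$ be the difference of
their carries. The two words have the same value in \eqref{eq:coarse}. So by
\eqref{eq:digit-z}, \eqref{eq:bin}, and \eqref{eq:word-cost}, equation
\eqref{eq:cycle} takes the form
$$
\ip{\sigma-\Theta^4\sigma^0}\eta+\ip{\tau-\Theta^4\tau^0}{\Delta w}=E,
\qquad|E|\le2S\Theta^3,
$$
where $E$ does not depend on $s$. The equations of the exchange lines
determine $\sigma$ along the spanning trees. The equation of $\lambda_i$ then
determines $\tau_i$. Hence the vectors $\eta_1,\dots,\eta_p$ of the flips form
a basis of $\R^p$, and the unique solution $s$ satisfies
$$
\norm{\sigma-\Theta^4\sigma^0}_1+\norm{\tau-\Theta^4\tau^0}_1
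=O(p^2S\Theta^3)=o(\Theta^4).
$$
In particular $s$ is admissible.

For this $s$, apart from terms that depend only on the lines, $\psi(o,o')$ is
$\Theta^4$ times the sum of the two integers \eqref{eq:coarse}, plus an error
$o(\Theta^4)$. So replacing a word that is not live by a live word strictly
lowers the cost, and cells use only live words. On live words every mixed
difference is at most $-2S^7+12LS^6+\frac15<0$. Thus Lemma~\ref{lem:trees}
applies to every digit rectangle. By Lemma~\ref{lem:monge}(i), a flip on live
words is a cell exactly when it satisfies \eqref{eq:cycle}. In particular the
$p$ chosen flips are cells.

Call a flip \emph{long} if its cycle has at least $D^2$ edges. The two live
words of a line of the scheme occupy a uniformly random pair of places in
their ordered list. With probability $1-o(1)$ these places are at least
$D^{15/4}$ apart, and then every staircase with no run longer than $D^{3/2}$
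is long. By Lemma~\ref{lem:paths}(ii), the expected number of long flips at
$\lambda$ is at least $(1-1/K)\wt(\lambda)N_R$. These numbers are independent
for the $p$ lines, and $(1-1/K)^p\ge4^{-r}$.

Now fix the positions and a choice of $p$ long flips, leaving the vectors
$\xi$ random. By \eqref{eq:cycle} and Lemma~\ref{lem:sums}(ii), the variables
$\ip s{\eta_1},\dots,\ip s{\eta_p}$ are independent, and their atoms have mass
at most $6^L/X$. The same bound on atoms then holds for $\ip s\eta$, for any
fixed $\eta\ne0$.

Any other digit rectangle has at most $2SN_R$ flips on its live words. Each
has $\eta\ne0$, and its vector $\zeta$ is independent of $s$. So each is a
cell with probability at most $6^L/X$. By Lemma~\ref{lem:trees} and
\eqref{eq:sizes}, the expected number of ways to choose tree cells in all
these rectangles is at least
$$
\bigl(1-n(2S)^26^L/X\bigr)\prod N_R\ge\tfrac12\prod N_R.
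$$

The cells determine the split lines and their vectors $\eta$, and these
determine the scheme. So no choice is counted twice. Summing over the schemes
and using Claim~2 proves the proposition.
\end{proof}

\appendix
\section{Sampling estimates}\label{sec:sampling}

\begin{proof}[Proof of Lemma~\ref{lem:paths}]
We use the Dvoretzky--Kiefer--Wolfowitz inequality \cite{DKW}: the empirical
distribution function of $N$ independent samples differs somewhere by more
than $\delta$ from the true one with probability at most $Ce^{-2N\delta^2}$.

Generate a uniform path by giving its horizontal and vertical steps
independent uniform times in $[0,1]$. Apply the inequality to each kind of
step, with $\delta=(\log m)/(4\sqrt m)$ in (i) and $\delta=D^{-3/2}/4$ in
(ii). This gives both bounds on the distance from the diagonal.

Generate a uniform chain by choosing its starting point uniformly, and letting
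each pair move at two independent uniform times. A pair still has rank zero at
time $\vartheta$ with probability $(1-\vartheta)^2$. Apply the inequality to
all $m$ times and to the $m/2$ first times. This gives the estimate for
$\rho_0$.

If one kind of step has proportion $\vartheta$, then $k$ given steps are all
of this kind with probability at most $\vartheta^k$. Here $\vartheta=\frac12$
in (i) and $\vartheta\le1-1/(2D)$ in (ii). A union bound excludes long runs.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sums}]
Condition on $t_*$. Let $\mathcal B$ be the box $[D_0]^{L_1-1}$ in the noise
coordinates other than $*$, so that $|\mathcal B|\ge50t_*$. Let $Y$ count the
ordered pairs of points of $\mathcal B$ whose inner products with $t$ agree
modulo $t_*$. Two distinct points agree with probability $1/t_*$. So the
variable $Y-|\mathcal B|^2/t_*$, which is nonnegative by the Cauchy--Schwarz
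inequality, has mean at most $|\mathcal B|$. By Markov's inequality,
$Y<3|\mathcal B|^2/(2t_*)$ with probability at least $0.96$.

In that case the inner products take more than $2t_*/3$ values modulo $t_*$,
and every residue class is a difference of two of them. Such a difference has
absolute value at most $3LD_0t_*$. To reach a given $N$ with $|N|\le6LX$, it
remains to add a multiple of $t_*$ with coefficient at most
$3LD_0+6L\le4LD_0$ in absolute value. Thus $t\in\cT$.

(i) Let $\Gamma'$ be uniform in the smaller box
$\norm{\Gamma'}_\infty\le D/4-4LD_0$. Since $L^2D_0=o(D)$, this box contains at
least half of the original points. Add to $\Gamma'$ an independent uniform
point of $[-\frac12,\frac12]^{L_1}$. The inner product of the sum with $t$ has
an even log-concave density, supported in $[-2DLX,2DLX]$. So it lies in
$[-LX,LX]$ with probability at least $1/(2D)$, and then
$|\ip t{\Gamma'}|\le4LX$. Hence some integer $N'$ with $|N'|\le4LX$ is
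attained by $\ip t{\Gamma'}$ with probability at least $c/(DLX)$. Translate
its solutions by a vector of sup-norm at most $4LD_0$ representing $N-N'$. The
translates lie in the original box, which proves (i).

(ii) Consider the points on one level set of $\ip t\cdot$ in a box with $D$
integers on each side. Translate them by vectors of sup-norm at most $4LD_0$
representing $1,\dots,X$. The $X$ translates are disjoint and lie in a box
with $2D$ integers on each side. So there are at most $(2D)^{L_1}/X$ such
points.

The coordinates of $\Gamma$ are independent shifted binomial variables. They
are unimodal, and their atoms have mass at most $1/D$. Split $\Z$ into
intervals of $D$ integers. By unimodality, the largest atoms of these
intervals have total mass at most $3/D$. Summing over the products of such
intervals gives
$$
\Prob\{\ip t\Gamma=N\}\le(3/D)^{L_1}(2D)^{L_1}/X\le6^L/X.
$$
\end{proof}

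\end{document}
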